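\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Length}{\operatorname{Length}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title[Free boundary minimal surfaces of arbitrary index]{Topology and area of free boundary minimal surfaces of arbitrary index}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $N$ be a Riemannian $3$-manifold with nonnegative scalar curvature and weakly mean convex boundary. Let $\Sigma$ be a compact connected orientable two-sided free boundary minimal surface in $N$, of genus $g$, with $k\geq 0$ boundary components and Morse index $m\geq 1$. We show that $2(g-1)+3k\leq 32m$, and that $R_0\Area(\Sigma)\leq 4\pi(8m-k)$ if the scalar curvature is at least $R_0$. If the Ricci curvature is nonnegative and the boundary is weakly convex, then $18(g-1)+15k\leq 64m$. These estimates extend the index one bounds of Chen, Fraser and Pang to every index, and they improve the known bounds for closed surfaces. They follow from an inequality for Laplace eigenvalues, which also shows that the supremum of $\lambda_1\Area$ over closed orientable surfaces of genus $g$ is asymptotic to $\pi g$.
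\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a $3$-dimensional Riemannian manifold with smooth boundary. A compact immersed surface $(\Sigma,\partial\Sigma)\rightarrow(N,\partial N)$ is a {\em free boundary minimal surface} if its mean curvature vanishes and it meets $\partial N$ at a right angle along $\partial\Sigma$. Both boundaries are allowed to be empty. Chen, Fraser and Pang \cite{CFP} proved two theorems about such surfaces. The first is an existence theorem, which we do not address. The second restricts the topology and area of surfaces of index $0$ or $1$ under curvature assumptions on $N$. In this article we extend all three parts of the second theorem to surfaces of any index, with constants that do not depend on $N$, and we add a genus bound in the scalar curvature case.

We write $R$ for the trace of the Ricci tensor of $N$, which is twice the quantity called scalar curvature in \cite{CFP}. We write $H$ for the mean curvature of $\partial N$, equal to $2$ for the Euclidean unit ball, and $A$ for the second fundamental form of $\Sigma$. Our main result is:

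\begin{theorem} \label{thm:main}
Let $\Sigma$ be a compact connected orientable two-sided free boundary minimal surface in a Riemannian $3$-manifold $N$. Suppose $\Sigma$ has genus $g$, $k\geq 0$ boundary components, and index $m\geq 1$.
\begin{enumerate}
\item[$(i)$] If $\Ric\geq 0$ and $\partial N$ is weakly convex, then
\[
   18(g-1)+15k\leq 64m.
\]
In particular $g\leq 4m$.

\item[$(ii)$] If $R\geq 0$ and $H\geq 0$, then
\[
   2(g-1)+3k\leq 32m.
\]
In particular, if $\Sigma$ has index $1$ and nonempty boundary, then $g\leq 15$.

\item[$(iii)$] If $R\geq R_0$ and $H\geq H_0$ for constants $R_0,H_0\geq 0$, then
\[
   R_0\Area(\Sigma)+2H_0\Length(\partial\Sigma)+\int_\Sigma|A|^2\,d\mu\leq 4\pi(8m-k).
\]
\end{enumerate}
\end{theorem}

The manifold $N$ need not be complete, and the curvature assumptions are used only along $\Sigma$.

For index $1$, Theorem 1.2 of \cite{CFP} gives $g+k\leq 3$ ($g$ even) or $g+k\leq 4$ ($g$ odd) in case $(i)$. In case $(ii)$ it gives $k\leq 5$ or $k\leq 7$, with no restriction on $g$, and in case $(iii)$ it gives $R_0\Area(\Sigma)\leq 4\pi(7-(-1)^g-k)$. At $m=1$ these bounds remain sharper than ours in case $(i)$ and for small genus. Longa \cite{Lo} extended them to capillary surfaces. For higher index, Carlotto and Franz \cite{CF} showed by a compactness argument that an index bound implies bounds on area and topology in a fixed compact manifold, under positivity assumptions on $R$ and $H$. Ambrozio, Carlotto and Sharp \cite{ACS} and Sargent \cite{Sa} obtained linear estimates, with better constants than ours, in domains of Euclidean space.

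The closest earlier work is that of Caniato \cite{Ca} on closed surfaces. He proved that $g\leq 8m+1$ when $\Ric\geq 0$. In a closed manifold with $R>0$, he bounded the genus, area and total curvature linearly in the index, with constants depending on the ambient metric. Parts $(ii)$ and $(iii)$ with $k=0$ make these constants universal, and the genus bound now requires only $R\geq 0$. Caniato also asked for the best constant $C_*$ in the inequality $g\leq C_*m$ under positive Ricci curvature, and whether his value $8$ can be lowered. An example of Ros shows that $C_*\geq 3$ (see \cite{Ca}). Part $(i)$ gives $C_*\leq 4$; we do not determine $C_*$.

Theorem \ref{thm:main} is deduced from an eigenvalue estimate. When $R\geq 0$, the Gauss-Bonnet theorem shows that the potential of the Jacobi operator of a closed minimal surface has integral at least $4\pi(g-1)$. To control the genus we therefore need a bound for the normalized eigenvalues of a surface that grows more slowly than $4\pi g$. The bounds of Yang and Yau \cite{YY} and of Caniato \cite{Ca} grow exactly at this rate, and those of Korevaar \cite{Ko} and Hassannezhad \cite{Ha} involve unspecified constants. For the first eigenvalue the rate was lowered by Karpukhin and Vinokurov \cite{KV} and by Ros \cite{R2}. If $\Lambda_1(g)$ denotes the supremum of $\lambda_1\Area$ over closed orientable surfaces of genus $g$, Ros proved that $\limsup\Lambda_1(g)/g\leq 4(3-\sqrt5)\pi\approx 3.056\pi$. We find the sharp rate, for all eigenvalues.

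\begin{theorem} \label{thm:eigen}
Let $\Sigma$ be a compact connected orientable Riemannian surface of genus $g$, with or without boundary. Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be its Neumann eigenvalues, and let $m\geq 1$. Then:
\begin{enumerate}
\item[$(i)$] $\lambda_m\Area(\Sigma)\leq 2\pi\big(\sqrt{2m}+\sqrt{2m+g-1}\,\big)^2$;

\item[$(ii)$] for each $\epsilon>0$ there is a constant $C_\epsilon$, depending only on $\epsilon$, such that
\[
   \lambda_m\Area(\Sigma)\leq(\pi+\epsilon)g+C_\epsilon m.
\]
\end{enumerate}
The coefficient $\pi$ in $(ii)$ is optimal, and $\lim_{g\rightarrow\infty}\Lambda_1(g)/g=\pi$.
\end{theorem}

We use balanced holomorphic test maps, a method that goes back to Hersch \cite{He}, Yang and Yau \cite{YY}, and Bourguignon, Li and Yau \cite{BLY}. In \cite{BLY} the test map sends a point of a projective curve to the orthogonal projection onto the corresponding line in $\C^n$. Ros \cite{R1, R2} and Karpukhin and Vinokurov \cite{KV} improved this map by using the tangent line of the curve as well. Caniato \cite{Ca} showed, for the map of \cite{BLY}, that each low eigenfunction absorbs at most a fraction $1/n$ of the squared $L^2$ norm of a balanced map, and we use his estimate in a more general form. The new step is to use the entire osculating flag of the curve and let $n\rightarrow\infty$. The projections onto the osculating spaces are mutually orthogonal for the Dirichlet integral, and the Pl\"ucker formulas turn the estimate into a one-dimensional inequality of Hardy type. We also need to remove the negative part of the Jacobi potential, and the boundary term, with no loss in the constants. For closed manifolds a reduction to nonnegative potentials was found by Grigor'yan, Nadirashvili and Sire \cite{GNS}. We give a different argument, which covers the boundary term.

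\section{Reduction to a positive potential}

In this section $\Sigma$ is a compact connected Riemannian surface with area element $d\mu$ and outward unit conormal $\eta$. Given $V\in C^\infty(\Sigma)$ and $b\in C^\infty(\partial\Sigma)$, of arbitrary sign, set
\begin{equation} \label{eq:Q}
\begin{split}
   Q(f)&=\int_\Sigma\big(|\nabla f|^2-Vf^2\big)\,d\mu-\int_{\partial\Sigma}bf^2\,ds,\\
   \mathcal V&=\int_\Sigma V\,d\mu+\int_{\partial\Sigma}b\,ds.
\end{split}
\end{equation}
The index of a quadratic form on $W^{1,2}(\Sigma)$ is the largest dimension of a subspace on which it is negative definite.

\begin{proposition} \label{prop:positive}
Suppose $\mathcal V>0$ and $Q$ has index $m$. Then for every $\epsilon>0$ there is a smooth conformal metric on $\Sigma$ with area greater than $\mathcal V-\epsilon$ whose Neumann eigenvalue $\lambda_m$ is at least $1$.
\end{proposition}

\begin{proof}
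Write $|\Sigma|=\Area(\Sigma)$. For $\beta>0$ we consider the problem
\begin{equation} \label{eq:liouville}
   \Delta u+V=e^{\beta u}\ \text{ in }\Sigma,\qquad
   \frac{\partial u}{\partial\eta}=b\ \text{ on }\partial\Sigma.
\end{equation}
By the definition of $\mathcal V$, the linear problem $\Delta v+V=\mathcal V/|\Sigma|$, $\partial v/\partial\eta=b$ has a smooth solution $v$. Since $\mathcal V>0$, for a large constant $c$ the functions $v-c$ and $v+c$ are a subsolution and a supersolution of (\ref{eq:liouville}). Hence (\ref{eq:liouville}) has a smooth solution $u=u_\beta$, and integrating the equation gives $\int_\Sigma e^{\beta u}\,d\mu=\mathcal V$.

Let $U_\beta=\max u_\beta$. We claim that
\begin{equation} \label{eq:sup}
   \limsup_{\beta\rightarrow\infty}U_\beta\leq 0.
\end{equation}
Given $\delta>0$, choose a smooth function $w$ with $|w|\leq\delta$ and $\partial w/\partial\eta=b$. For example, take $w=-b\,\zeta(r)$ in a collar of $\partial\Sigma$, where $r$ is the distance to the boundary and $\zeta$ is a small function, supported near $0$, with $\zeta'(0)=1$. Let $p$ be a maximum point of $u-w$. The gradient of $u-w$ vanishes at $p$ even if $p\in\partial\Sigma$, because the normal derivative is zero there. So in all cases the Hessian at $p$ is nonpositive, and
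\[
   e^{\beta u(p)}=(\Delta u+V)(p)\leq C_\delta:=\max_\Sigma(\Delta w+V).
\]
Thus $U_\beta\leq 2\delta+\beta^{-1}\log C_\delta$, which proves (\ref{eq:sup}).

Now define $\rho=e^{(\beta+2)u-2U_\beta}$. By Jensen's inequality,
\[
   \int_\Sigma\rho\,d\mu\geq e^{-2U_\beta}\,|\Sigma|\Big(\frac{\mathcal V}{|\Sigma|}\Big)^{1+2/\beta}.
\]
By (\ref{eq:sup}) we may fix $\beta$ so large that $\int_\Sigma\rho\,d\mu>\mathcal V-\epsilon$. For any $f$ we have
\[
   |\nabla(e^uf)|^2=e^{2u}\big(|\nabla f|^2-f^2|\nabla u|^2-f^2\Delta u\big)
   +\operatorname{div}\big(e^{2u}f^2\nabla u\big).
\]
When we integrate and use (\ref{eq:liouville}), the boundary terms cancel, and we get
\begin{align*}
   Q(e^uf)&=\int_\Sigma e^{2u}\big(|\nabla f|^2-f^2|\nabla u|^2-e^{\beta u}f^2\big)\,d\mu\\
   &\leq e^{2U_\beta}\int_\Sigma\big(|\nabla f|^2-\rho f^2\big)\,d\mu.
\end{align*}
Since $f\mapsto e^uf$ is injective, the form $\int_\Sigma(|\nabla f|^2-\rho f^2)\,d\mu$ has index at most $m$. Multiply the metric of $\Sigma$ by $\rho$. By the conformal invariance of the Dirichlet integral, the new metric has at most $m$ Neumann eigenvalues below $1$, so $\lambda_m\geq 1$. Its area is $\int_\Sigma\rho\,d\mu$.
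\end{proof}

\section{Osculating flags of a holomorphic curve} \label{sec:flags}

Let $\Sigma$ be a compact connected oriented Riemannian surface of genus $g$. We cap off the boundary components with disks and extend the metric smoothly. This makes $\Sigma$ a domain in a closed Riemann surface $X$ of genus $g$. On Hermitian matrices we use the inner product $\langle Y,Z\rangle=\tr(YZ)$.

Let $L$ be a holomorphic line bundle of degree $d$ on $X$, and let $s_1,\dots,s_n$, $n\geq 2$, be linearly independent holomorphic sections of $L$. In a local coordinate $z=x+iy$ and a local trivialization, $s=(s_1,\dots,s_n)^T$ is a holomorphic map to $\C^n$. For $1\leq j\leq n$ put
\[
   \sigma_j=s\wedge s'\wedge\cdots\wedge s^{(j-1)}.
\]
We recall the classical properties of these expressions (see \cite{GH}, Chapter 2, Section 4). Under changes of coordinate and trivialization, $\sigma_j$ transforms as a holomorphic section of $L_j\otimes\Lambda^j\C^n$, where
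\[
   L_j=L^{j}\otimes K_X^{j(j-1)/2},\qquad \deg L_j=jd+j(j-1)(g-1),
\]
and $K_X$ is the canonical bundle. The Wronskian of linearly independent holomorphic functions is not identically zero, so $\sigma_j\not\equiv 0$. Dividing out the zeros of $\sigma_j$ gives a holomorphic map $O_j$ from $X$ to the Grassmannian of $j$-planes in $\C^n$. Away from these zeros $O_j$ is the span of $s,\dots,s^{(j-1)}$, and $O_1\subset\cdots\subset O_n=\C^n$ everywhere. The degree $d_j$ of $O_j$ in the Pl\"ucker embedding is $\deg L_j$ minus the number of zeros of $\sigma_j$. Therefore
\begin{equation} \label{eq:degree}
   d_j=\frac1\pi\int_X\partial_z\partial_{\bar z}\log|\sigma_j|^2\,dx\,dy\leq jd+j(j-1)(g-1),
\end{equation}
where the integral is taken away from the zeros. Let $\Pi_j$ be the orthogonal projection onto $O_j$. It is a smooth map from $X$ to the Hermitian matrices.

\begin{lemma} \label{lem:energy}
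For $1\leq i,j\leq n-1$,
\[
   \int_X\langle\nabla\Pi_i,\nabla\Pi_j\rangle\,d\mu=4\pi d_j\,\delta_{ij}.
\]
\end{lemma}

\begin{proof}
We work away from the finitely many zeros of $\sigma_n$. Set $O_0=0$, and let $w_j$ be the component of $s^{(j-1)}$ orthogonal to $O_{j-1}$. Then $w_1,\dots,w_n$ is an orthogonal basis of $\C^n$, and $\sigma_j=w_1\wedge\cdots\wedge w_j$.

Let $\xi$ be one of $s,\dots,s^{(j-1)}$. Differentiating $\Pi_j\xi=\xi$ gives
\[
   (\partial_{\bar z}\Pi_j)\xi=0,\qquad(\partial_z\Pi_j)\xi=(I-\Pi_j)\xi'.
\]
The first identity says that $(\partial_{\bar z}\Pi_j)\Pi_j=0$, and taking adjoints gives $\Pi_j\partial_z\Pi_j=0$. Differentiating $\Pi_j^2=\Pi_j$, we conclude that $\partial_z\Pi_j=(\partial_z\Pi_j)\Pi_j$, so $\partial_z\Pi_j$ vanishes on $O_j^\perp$. The second identity shows that $\partial_z\Pi_j$ vanishes on $O_{j-1}$ and maps $w_j$ to $w_{j+1}$. Hence $\partial_z\Pi_j=w_{j+1}w_j^*/|w_j|^2$, and
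\[
   \langle\nabla\Pi_i,\nabla\Pi_j\rangle\,d\mu
   =4\operatorname{Re}\tr\big(\partial_z\Pi_i\,(\partial_z\Pi_j)^*\big)\,dx\,dy
   =4\delta_{ij}\frac{|w_{j+1}|^2}{|w_j|^2}\,dx\,dy.
\]
On the other hand, $\sigma_j'=s\wedge\cdots\wedge s^{(j-2)}\wedge s^{(j)}$ is the sum of a multiple of $\sigma_j$ and the vector $w_1\wedge\cdots\wedge w_{j-1}\wedge w_{j+1}$, which is orthogonal to $\sigma_j$. Thus
\[
   \partial_z\partial_{\bar z}\log|\sigma_j|^2
   =\frac{|\sigma_j|^2|\sigma_j'|^2-|\langle\sigma_j',\sigma_j\rangle|^2}{|\sigma_j|^4}
   =\frac{|w_{j+1}|^2}{|w_j|^2},
\]
and the lemma follows from (\ref{eq:degree}).
\end{proof}

Replacing $s$ by $Bs$, with $B\in SL(n,\C)$, replaces $\sigma_j$ by $B\sigma_j$, where $B$ acts on $\Lambda^j\C^n$ in the usual way. This does not change the degrees $d_j$. We use this freedom to balance the flag. The proof minimizes a functional of Kempf-Ness type; compare \cite{BLY} and \cite{BG}.

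\begin{lemma} \label{lem:balance}
Let $c_1,\dots,c_{n-1}\geq 0$. There is $B\in SL(n,\C)$ such that, after $s$ is replaced by $Bs$, the matrix $\sum_{j}c_j\int_\Sigma\Pi_j\,d\mu$ is a multiple of the identity.
\end{lemma}

\begin{proof}
We may assume that some $c_j$ is positive. Define a smooth function on $SL(n,\C)$ by
\[
   \Psi(B)=\sum_{j=1}^{n-1}c_j\int_\Sigma\log\frac{|B\sigma_j|}{|\sigma_j|}\,d\mu.
\]
We will show that $\Psi$ attains its minimum. Fix Hermitian metrics on the bundles $L_j$. For $U\in U(n)$, let $W_j(U)$ be the Wronskian of the first $j$ entries of $Us$. This is the coefficient of $e_1\wedge\cdots\wedge e_j$ in $U\sigma_j$. It is a nonzero holomorphic section of $L_j$, and it depends continuously on $U$. We claim that
\begin{equation} \label{eq:L1}
   \sup_{U\in U(n)}\int_X\big|\log|W_j(U)|\big|\,d\mu<\infty.
\end{equation}
Given $U_0$, cover $X$ by finitely many coordinate disks, each relatively compact in a chart over which $L_j$ is trivial, whose centers are not zeros of $W_j(U_0)$. For $U$ near $U_0$, the mean value inequality for subharmonic functions bounds the integral of $\log|W_j(U)|$ over each disk from below. Since $\log|W_j(U)|$ is uniformly bounded above, its $L^1$ norm is bounded for $U$ near $U_0$. The compactness of $U(n)$ now gives (\ref{eq:L1}).

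Write $B=U_1\operatorname{diag}(e^{a_1},\dots,e^{a_n})U_2$, with $U_1,U_2$ unitary, $a_1\geq\cdots\geq a_n$ and $\sum a_i=0$. Then $a_1=\log\|B\|\geq 0$, and
\[
   |B\sigma_j|\geq e^{a_1+\cdots+a_j}|W_j(U_2)|.
\]
The partial sums $a_1+\cdots+a_j$ are concave in $j$ and vanish for $j=n$, so they are at least $a_1/(n-1)$ for $1\leq j\leq n-1$. Since $|\sigma_j|$ is bounded above, (\ref{eq:L1}) gives
\[
   \Psi(B)\geq c\log\|B\|-C
\]
for constants $c>0$ and $C$. Bounded closed subsets of $SL(n,\C)$ are compact, so $\Psi$ has a minimum point $B$.

After we replace $s$ by $Bs$, the minimum is at the identity. For every traceless Hermitian matrix $Z$ we then have
\[
   0=\frac{d}{dt}\Psi(e^{tZ})\Big|_{t=0}=\sum_{j=1}^{n-1}c_j\int_\Sigma\tr(Z\Pi_j)\,d\mu,
\]
which is the assertion.
\end{proof}

\section{Eigenvalues of bordered Riemann surfaces}

We keep the notation of Section \ref{sec:flags}. Let $\lambda_m$, $m\geq 1$, be the $m$-th nonzero Neumann eigenvalue of $\Sigma$, and put $\bar\lambda_m=\lambda_m\Area(\Sigma)$.

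\begin{proposition} \label{prop:discrete}
Suppose $X$ carries a line bundle of degree $d$ with $n\geq 2$ linearly independent holomorphic sections. Then for all $x_1\geq\cdots\geq x_n\geq 0$,
\begin{multline} \label{eq:discrete}
   \bar\lambda_m\bigg(\sum_{j=1}^nx_j^2-\frac mn\Big(\sum_{j=1}^nx_j\Big)^2\bigg)\\
   \leq 4\pi\sum_{j=1}^{n-1}\big(jd+j(j-1)(g-1)\big)(x_j-x_{j+1})^2.
\end{multline}
\end{proposition}

\begin{proof}
Let $c_j=x_j-x_{j+1}$, balance the flag by Lemma \ref{lem:balance}, and define
\[
   F=x_nI+\sum_{j=1}^{n-1}c_j\Pi_j.
\]
At each point $F$ is a nonnegative Hermitian matrix with eigenvalues $x_1,\dots,x_n$. So $|F|^2=\sum x_j^2$ and $\tr F=\tau:=\sum x_j$ are constant, and
\begin{equation} \label{eq:balanced}
   \int_\Sigma F\,d\mu=\frac{\tau\Area(\Sigma)}{n}\,I.
\end{equation}
By Lemma \ref{lem:energy},
\[
   \int_\Sigma|\nabla F|^2\,d\mu\leq\int_X|\nabla F|^2\,d\mu=4\pi\sum_{j=1}^{n-1}d_jc_j^2,
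\]
and by (\ref{eq:degree}) this is at most the right side of (\ref{eq:discrete}).

The kernel $G(p,q)=\tr\big(F(p)F(q)\big)$ is symmetric and nonnegative, and by (\ref{eq:balanced}) its integral over $q\in\Sigma$ is $\tau^2\Area(\Sigma)/n$. Let $\psi$ be a real function with $\int_\Sigma\psi^2\,d\mu=1$. Using $2\psi(p)\psi(q)\leq\psi(p)^2+\psi(q)^2$, we get
\begin{equation} \label{eq:schur}
   \Big|\int_\Sigma\psi F\,d\mu\Big|^2
   =\int_\Sigma\int_\Sigma G(p,q)\psi(p)\psi(q)\,d\mu(p)\,d\mu(q)
   \leq\frac{\tau^2\Area(\Sigma)}{n}.
\end{equation}
Let $\psi_0,\psi_1,\dots$ be an orthonormal basis of Neumann eigenfunctions. We expand the components of $F$, taken in an orthonormal basis of the Hermitian matrices, in these eigenfunctions. Together with (\ref{eq:schur}) this gives
\begin{align*}
   \int_\Sigma|\nabla F|^2\,d\mu
   &\geq\lambda_m\bigg(\int_\Sigma|F|^2\,d\mu-\sum_{i=0}^{m-1}\Big|\int_\Sigma\psi_iF\,d\mu\Big|^2\bigg)\\
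   &\geq\bar\lambda_m\Big(\sum_{j=1}^nx_j^2-\frac{m\tau^2}{n}\Big). \qedhere
\end{align*}
\end{proof}

\begin{remark}
For $m=1$, $n=2$ and $x=(1,0)$, inequality (\ref{eq:discrete}) is the Yang-Yau bound $\bar\lambda_1\leq 8\pi d$, whose proof underlies the estimates of \cite{CFP}. The choice $x=(1,0,\dots,0)$ with general $m$ and $n$ gives the estimate of \cite{Ca} for constant potentials. Sequences with $x_j=0$ for $j\geq 3$ correspond to the test maps of \cite{R1, KV, R2}.
\end{remark}

By the Riemann-Roch theorem, every line bundle of degree $d=n+g-1$ has at least $n$ independent sections. So Proposition \ref{prop:discrete} applies for every $n\geq 2$, with weights
\begin{equation} \label{eq:weights}
   jd+j(j-1)(g-1)=jn+j^2(g-1).
\end{equation}
We now let $n\rightarrow\infty$.

\begin{corollary} \label{cor:continuous}
Suppose $g\geq 1$. For every nonincreasing, integrable Lipschitz function $\varphi:[0,\infty)\rightarrow[0,\infty)$,
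\begin{equation} \label{eq:continuous}
   \bar\lambda_m\bigg(\int_0^\infty\varphi^2\,dt-m\Big(\int_0^\infty\varphi\,dt\Big)^2\bigg)
   \leq 4\pi\int_0^\infty\big(t+(g-1)t^2\big)(\varphi')^2\,dt.
\end{equation}
\end{corollary}

\begin{proof}
Let $\omega(t)=t+(g-1)t^2$, so that the weight (\ref{eq:weights}) is $n^2\omega(j/n)$. Take $x_j=\varphi(j/n)$ in (\ref{eq:discrete}). By the Cauchy-Schwarz inequality and the monotonicity of $\omega$,
\[
   n\,\omega(j/n)(x_j-x_{j+1})^2\leq\int_{j/n}^{(j+1)/n}\omega\,(\varphi')^2\,dt.
\]
Dividing (\ref{eq:discrete}) by $n$ and letting $n\rightarrow\infty$, we obtain (\ref{eq:continuous}) with all integrals taken over $[0,1]$. Passing to $[0,\infty)$ does not decrease the right side. It does not increase the left side, because $\varphi$ is nonincreasing and $m\geq 1$, so that
\[
   \int_1^\infty\varphi^2\leq\int_0^1\varphi\cdot\int_1^\infty\varphi
   \leq m\bigg(\Big(\int_0^\infty\varphi\Big)^2-\Big(\int_0^1\varphi\Big)^2\bigg). \qedhere
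\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
First suppose $g=0$. Take $n=2m$, $d=n-1$ and $x=(1,0,\dots,0)$ in (\ref{eq:discrete}). This gives
\[
   \bar\lambda_m\leq 8\pi(2m-1)\leq 2\pi\big(\sqrt{2m}+\sqrt{2m-1}\,\big)^2,
\]
which proves $(i)$ and $(ii)$ in this case. From now on let $g\geq 1$.

\vspace{2mm}

\textbf{Part (i)} Take $\varphi(t)=e^{-\kappa t}$ with $\kappa>2m$. Then (\ref{eq:continuous}) reads
\[
   \bar\lambda_m\Big(\frac1{2\kappa}-\frac m{\kappa^2}\Big)\leq\pi\Big(1+\frac{g-1}{\kappa}\Big).
\]
Writing $\kappa=2m+y$ with $y>0$, we get
\[
   \frac{\bar\lambda_m}{2\pi}\leq\frac{\kappa(\kappa+g-1)}{\kappa-2m}
   =4m+g-1+y+\frac{2m(2m+g-1)}{y}.
\]
The choice $y=\sqrt{2m(2m+g-1)}$ gives $(i)$.

\vspace{2mm}

\textbf{Part (ii)} For $p>1/2$, the function $\phi_p(t)=(1+t)^{-p}$ satisfies
\[
   \int_0^\infty t^2(\phi_p')^2\,dt=\frac{p}{2p+1}\int_0^\infty\phi_p^2\,dt<\infty,
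\]
and $p/(2p+1)\rightarrow 1/4$ as $p\rightarrow 1/2$. Fix $\delta\in(0,1)$. Taking $p$ close to $1/2$, and then normalizing $\max\{\phi_p-a,0\}$ for a small $a>0$, we find a compactly supported nonincreasing Lipschitz function $\phi\geq 0$, depending only on $\delta$, with
\[
   \int_0^\infty\phi^2\,dt=1,\qquad\int_0^\infty t^2(\phi')^2\,dt\leq\frac14+\delta.
\]
Apply (\ref{eq:continuous}) to $\varphi(t)=\phi(\kappa t)$, where $\kappa=m\delta^{-1}\big(\int_0^\infty\phi\big)^2$, and multiply by $\kappa$. The result is
\[
   (1-\delta)\bar\lambda_m\leq(1+4\delta)\pi(g-1)+4\pi\kappa\int_0^\infty t(\phi')^2\,dt.
\]
The last term is $m$ times a constant depending only on $\delta$. Taking $\delta$ small gives $(ii)$.

\vspace{2mm}

It follows that $\limsup\Lambda_1(g)/g\leq\pi$. Hide and Magee \cite{HM} constructed closed hyperbolic surfaces with genus tending to infinity and $\lambda_1\rightarrow 1/4$. These have area $4\pi(g-1)$, so the coefficient $\pi$ is optimal. By the theorem of Anantharaman and Monk \cite{AM}, for each $\epsilon>0$ there is a closed hyperbolic surface with $\lambda_1\geq 1/4-\epsilon$ in every sufficiently large genus. Hence $\Lambda_1(g)/g\rightarrow\pi$.
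\end{proof}

\section{Topology of minimal surfaces of arbitrary index}

Let $\Sigma$ be a compact connected orientable two-sided free boundary minimal surface in $N$, of genus $g$ and with $k\geq 0$ boundary components. Let $\nu$ be a unit normal field and $K$ the Gauss curvature of $\Sigma$. Along $\partial\Sigma$, let $T$ be the unit tangent vector. The conormal $\eta$ is the outward unit normal of $\partial N$, and we write $\II(Y,Z)=\langle\nabla_Y\eta,Z\rangle$ for the second fundamental form of $\partial N$. Then $H=\II(T,T)+\II(\nu,\nu)$, and the geodesic curvature of $\partial\Sigma$ in $\Sigma$ is $\II(T,T)$.

The second variation of area in the direction $f\nu$ is the form $Q(f)$ of (\ref{eq:Q}), with
\[
   V=\Ric(\nu,\nu)+|A|^2,\qquad b=\II(\nu,\nu).
\]
If $e_1,e_2$ is an orthonormal frame tangent to $\Sigma$, the Gauss equation gives
\[
   V=\tfrac12\big(R+|A|^2\big)-K=\Ric(e_1,e_1)+\Ric(e_2,e_2)-2K.
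\]
By the Gauss-Bonnet theorem,
\[
   \int_\Sigma K\,d\mu+\int_{\partial\Sigma}\II(T,T)\,ds=-2\pi(2g-2+k).
\]
As in \cite{CFP}, we obtain two expressions for the total potential $\mathcal V$. The first is
\begin{equation} \label{eq:scalar}
   \frac{\mathcal V}{2\pi}=2(g-1)+k+E,
\end{equation}
where
\[
   E=\frac1{4\pi}\int_\Sigma\big(R+|A|^2\big)\,d\mu+\frac1{2\pi}\int_{\partial\Sigma}H\,ds.
\]
The second is
\begin{multline} \label{eq:ricci}
   \frac{\mathcal V}{2\pi}=4(g-1)+2k+\frac1{2\pi}\int_\Sigma\big(\Ric(e_1,e_1)+\Ric(e_2,e_2)\big)\,d\mu\\
   +\frac1{2\pi}\int_{\partial\Sigma}\big(2\,\II(T,T)+\II(\nu,\nu)\big)\,ds.
\end{multline}
The next estimate needs no curvature assumption.

\begin{proposition} \label{prop:general}
If $\Sigma$ has index $m\geq 1$, then for every $\theta>0$,
\begin{equation} \label{eq:theta}
   \frac{\mathcal V}{2\pi}\leq\big(\sqrt{2m}+\sqrt{2m+g-1}\,\big)^2
   \leq\frac{2(1+\theta)^2}{\theta}\,m+\Big(1+\frac1\theta\Big)(g-1).
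\end{equation}
\end{proposition}

\begin{proof}
The first inequality is trivial if $\mathcal V\leq 0$. Otherwise Proposition \ref{prop:positive} gives, for each $\epsilon>0$, a metric on $\Sigma$ with $\bar\lambda_m>\mathcal V-\epsilon$, and we apply Theorem \ref{thm:eigen}$(i)$ to this metric. The second inequality follows from $(x+y)^2\leq(1+\theta)x^2+(1+\theta^{-1})y^2$.
\end{proof}

Now we prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The three parts correspond to three values of $\theta$.

\vspace{2mm}

\textbf{Part (i)} $\Ric\geq 0$ and $\partial N$ is weakly convex.

\vspace{2mm}

Both integrals in (\ref{eq:ricci}) are nonnegative. Taking $\theta=5/3$ in (\ref{eq:theta}), we get
\[
   4(g-1)+2k\leq\frac{128}{15}m+\frac85(g-1),
\]
that is, $18(g-1)+15k\leq 64m$. In particular $g\leq 1+32m/9$, which is less than $4m$ when $m\geq 3$. Since $g$ is an integer, it also gives $g\leq 4$ when $m=1$ and $g\leq 8$ when $m=2$.

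\vspace{2mm}

\textbf{Part (ii)} $R\geq 0$ and $H\geq 0$.

\vspace{2mm}

Taking $\theta=3$ in (\ref{eq:theta}) and using (\ref{eq:scalar}), we get
\begin{equation} \label{eq:three}
   2(g-1)+3k+3E\leq 32m.
\end{equation}
The claim follows because $E\geq 0$. If $m=1$ and $k\geq 1$, then $2(g-1)\leq 29$, so $g\leq 15$.

\vspace{2mm}

\textbf{Part (iii)} $R\geq R_0$ and $H\geq H_0$.

\vspace{2mm}

Take $\theta=1$. The genus terms in (\ref{eq:scalar}) and (\ref{eq:theta}) cancel, and we are left with $k+E\leq 8m$. Since
\[
   4\pi E\geq R_0\Area(\Sigma)+2H_0\Length(\partial\Sigma)+\int_\Sigma|A|^2\,d\mu,
\]
the proof is complete.
\end{proof}

In a general compact manifold, Cordero-Misteli and Franz \cite{CMF} bounded the topology of an embedded free boundary minimal surface by a multiple of the product $(1+m)\Area(\Sigma)$. For closed surfaces, Caniato \cite{Ca} replaced such a product by a sum. We obtain the additive bound for orientable two-sided surfaces with free boundary.

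\begin{corollary}
If $N$ is compact, there is a constant $C$, depending only on $N$, such that every $\Sigma$ as above, of index $m\geq 0$, satisfies
\[
   2g+k\leq 32m+2+C\Area(\Sigma).
\]
\end{corollary}

\begin{proof}
Fix a vector field $Y$ on $N$ that equals the outward unit normal along $\partial N$. The first variation formula gives $\Length(\partial\Sigma)=\int_\Sigma\operatorname{div}_\Sigma Y\,d\mu$, which is at most a constant times $\Area(\Sigma)$. Since $R$ and $H$ are bounded, $-E\leq C'\Area(\Sigma)$ for some $C'=C'(N)\geq 0$. If $m\geq 1$, we apply (\ref{eq:three}). If $m=0$, then $\mathcal V=-Q(1)\leq 0$, and we apply (\ref{eq:scalar}).
\end{proof}

\begin{remark}
We do not expect the constants in Theorem \ref{thm:main} to be sharp, but the linear dependence on $m$ cannot be improved. The Lawson surface $\xi_{g,1}\subset S^3$, $g\geq 2$, has index $2g+3$ \cite{KW}. For the area, let $\Sigma$ be the product of an equator with $[0,\pi m]$ in $N=S^2\times[0,\pi m]$. Its Jacobi operator is $\Delta+1$ with the Neumann condition, so its index is $m$, while $R\cdot\Area(\Sigma)=4\pi^2m$. Thus the coefficient $32\pi$ of $m$ in part $(iii)$ is within a factor $8/\pi$ of the best possible.

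There is no analogue of parts $(i)$ and $(ii)$ for one-sided surfaces. In the round lens space $L(2p,1)$, a surface of least area in the nonzero class of $H_2(L(2p,1);\mathbb Z_2)$ is stable, and it has at least $p$ cross-caps by \cite{BW}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACS} L. Ambrozio, A. Carlotto, B. Sharp, {\em Index estimates for free boundary minimal hypersurfaces}, Math. Ann. 370 (2018).

\bibitem{AM} N. Anantharaman, L. Monk, {\em Friedman-Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

\bibitem{BG} L. Biliotti, A. Ghigi, {\em Satake-Furstenberg compactifications, the moment map and $\lambda_1$}, Amer. J. Math. 135 (2013).

\bibitem{BLY} J.-P. Bourguignon, P. Li, S.-T. Yau, {\em Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).

\bibitem{BW} G. Bredon, J. Wood, {\em Non-orientable surfaces in orientable $3$-manifolds}, Invent. Math. 7 (1969).

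\bibitem{Ca} R. Caniato, {\em Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

\bibitem{CF} A. Carlotto, G. Franz, {\em Inequivalent complexity criteria for free boundary minimal surfaces}, Adv. Math. 373 (2020).

\bibitem{CFP} J. Chen, A. Fraser, C. Pang, {\em Minimal immersions of compact bordered Riemann surfaces with free boundary}, Trans. Amer. Math. Soc. 367 (2015); arXiv:1209.1165.

\bibitem{CMF} S. Cordero-Misteli, G. Franz, {\em Estimating the Morse index of free boundary minimal hypersurfaces through covering arguments}, J. Reine Angew. Math. 807 (2024).

\bibitem{GH} P. Griffiths, J. Harris, {\em Principles of algebraic geometry}, Wiley, New York, 1978.

\bibitem{GNS} A. Grigor'yan, N. Nadirashvili, Y. Sire, {\em A lower bound for the number of negative eigenvalues of Schr\"odinger operators}, J. Differential Geom. 102 (2016); arXiv:1406.0317.

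\bibitem{Ha} A. Hassannezhad, {\em Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem}, J. Funct. Anal. 261 (2011).

\bibitem{He} J. Hersch, {\em Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B 270 (1970).

\bibitem{HM} W. Hide, M. Magee, {\em Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem{KW} N. Kapouleas, D. Wiygul, {\em The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. 8 (2020).

\bibitem{KV} M. Karpukhin, D. Vinokurov, {\em The first eigenvalue of the Laplacian on orientable surfaces}, Math. Z. 301 (2022).

\bibitem{Ko} N. Korevaar, {\em Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993).

\bibitem{Lo} E. Longa, {\em Low index capillary minimal surfaces in Riemannian $3$-manifolds}, arXiv:2104.05148.

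\bibitem{R1} A. Ros, {\em On the first eigenvalue of the Laplacian on compact surfaces of genus three}, J. Math. Soc. Japan 74 (2022); arXiv:2010.14857.

\bibitem{R2} A. Ros, {\em First eigenvalue of the Laplacian on compact surfaces for large genera}, Math. Z. 305 (2023); arXiv:2211.15172.

\bibitem{Sa} P. Sargent, {\em Index bounds for free boundary minimal surfaces of convex bodies}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{YY} P. Yang, S.-T. Yau, {\em Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 7 (1980).

\end{thebibliography}

\end{document}
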